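\documentclass[a4paper,leqno,11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate,enumitem}
\usepackage{hyperref}

\declaretheorem[name=Theorem,numberwithin=section]{thm}
\declaretheorem[name=Lemma,numberlike=thm]{lem}
\declaretheorem[name=Corollary,numberlike=thm]{cor}
\declaretheorem[name=Proposition,numberlike=thm]{prop}
\declaretheorem[name=Definition,numberlike=thm,style=definition]{defi}
\declaretheorem[name=Example,numberlike=thm,style=definition]{ex}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fw}{\mathfrak{w}}
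\DeclareMathOperator{\Min}{Min}

\title{Rank rigidity for coarse median groups and homomorphisms from higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove rank rigidity for finitely generated groups with a uniformly left-invariant coarse median structure of finite rank. Such a group decomposes, up to quasi-isometry and compatibly with its median, as a product of coarsely convex subsets, each of which carries a contracting element. In particular, it is virtually cyclic, acylindrically hyperbolic, or quasi-isometric to a product of two unbounded spaces. This generalizes rank rigidity both for cocompactly cubulated groups, due to Caprace--Sageev, and for hierarchically hyperbolic groups, due to Durham--Hagen--Sisto. We deduce that every finitely generated subgroup is virtually abelian or contains a non-abelian free group, and that homomorphisms from lattices in simple groups of higher rank have finite image.
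\end{abstract}

\section{Introduction}
Bowditch's \emph{coarse median spaces}~\cite{Bow13} carry a ternary operation which behaves on finite sets like the median of a $\mathrm{CAT}(0)$ cube complex. Examples include hyperbolic groups, cocompactly cubulated groups, mapping class groups and all hierarchically hyperbolic groups~\cite{BHS19}. The notion is meant to explain with one set of axioms why these groups resemble each other. In finite rank, this has been achieved for the quadratic isoperimetric inequality~\cite{Bow13} and for property~A~\cite{SW17}. If the median is moreover invariant, then the group has rapid decay~\cite{Bow14a}, and Zeidler~\cite{Zei16} showed that it receives only finitely many conjugacy classes of homomorphisms from any given Kazhdan group.

The main structure theorems, however, have been proved one class at a time. \emph{Rank rigidity} is the dichotomy between a product decomposition and the existence of a rank one element. It is due to Caprace--Sageev~\cite{CS11} for cube complexes and to Durham--Hagen--Sisto~\cite{DHS17} for hierarchically hyperbolic groups; see also~\cite{PS23}. The Tits alternative is known in both settings~\cite{SaW05,DHS17}, and Fioravanti~\cite{Fio18,Fio19} has carried much of the cubical theory over to median metric spaces. Homomorphisms from higher rank lattices to mapping class groups have finite image by Farb--Masur~\cite{FM98}, and Haettel~\cite{Hae20} extended this to hierarchically hyperbolic groups. Recently, Dru\c{t}u--Spriano--Zbinden~\cite{DSZ26} proved a weak form of rank rigidity, between linear divergence and the existence of a Morse element, for many non-positively curved groups. This weak form does not provide a product decomposition.

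The axioms of a coarse median supply neither hyperplanes nor a hierarchy. We show that, for an invariant median, they nevertheless imply rank rigidity, the Tits alternative and the finiteness theorem for lattices.

\subsection{Coarse median groups}
A map $\mu\colon X^3\to X$ on a metric space is a \emph{coarse median of rank at most $n$} if there are $\kappa\geq1$ and a non-decreasing function $h\colon\N\to\R_{\geq0}$ with the following properties.
\begin{enumerate}
\item We always have $d(\mu(x,y,z),\mu(x',y',z'))\leq\kappa\,(d(x,x')+d(y,y')+d(z,z'))+h(0)$.
\item For each finite $A\subseteq X$ there are a finite median algebra $\Pi$ of rank at most $n$ and a map $\lambda\colon\Pi\to X$ which commutes with the ternary operations up to an error $h(|A|)$, and such that $A$ lies in the $h(|A|)$-neighbourhood of $\lambda(\Pi)$.
\end{enumerate}
Following~\cite{Zei16}, a \emph{coarse median structure} is a coarse median up to bounded distance. It is \emph{uniformly invariant} under a group $H$ of isometries if $d(g\mu(x,y,z),\mu(gx,gy,gz))$ is bounded independently of $g\in H$ and $x,y,z\in X$. In this paper, a \emph{coarse median group} is a finitely generated group with a uniformly left-invariant coarse median structure of finite rank. This is the class treated in~\cite[Theorem~5.6]{Zei16}.

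A subset $A\subseteq X$ is \emph{$r$-convex} if $\mu(A,A,X)$ lies in the $r$-neighbourhood of $A$, and \emph{coarsely convex} if this holds for some $r$. It then inherits a coarse median structure. A map $p\colon X\to A$ is a \emph{coarse gate map} if $d(p(x),\mu(x,p(x),y))$ is bounded independently of $x\in X$ and $y\in A$.

We call a quasi-geodesic $(q_l)_{l\in\Z}$ in $X$ \emph{contracting} if there are a function $\tau\colon X\to\Z$ and a constant $r$ such that $|\tau(q_l)-l|\leq r$ for all $l$, and
\[
d(q_l,\mu(x,y,q_l))\leq r\qquad\text{whenever }\tau(y)<l<\tau(x).
\]
Then $x\mapsto q_{\tau(x)}$ has uniformly bounded image on every ball whose radius is a small fixed fraction of its distance to the quasi-geodesic. This is the contraction property of Masur--Minsky~\cite{MM99}, which in a quasi-geodesic space implies the Morse property.

\subsection{Statement of results}
\begin{restatable*}[Rank rigidity]{thm}{thmRank}\label{thm:rank}
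Let $G$ be an infinite coarse median group of rank at most $n$. Then there are unbounded coarsely convex subsets $X_1,\dots,X_m\subseteq G$, where $1\leq m\leq n$, coarse gate maps $p_j\colon G\to X_j$, and a subgroup $G_0$ of index at most $m!$ such that the following holds.
\begin{enumerate}
\item The map $(p_1,\dots,p_m)\colon G\to X_1\times\dots\times X_m$ is a quasi-isometry which carries the coarse median structure of $G$ to the product structure.
\item The group $G_0$ preserves the factors: $d(p_j(gx),p_j(g\,p_j(x)))$ is bounded independently of $g\in G_0$ and $x\in G$.
\item For each $j$ there is $g_j\in G_0$ such that $(p_j(g_j^l))_{l\in\Z}$ is a contracting quasi-geodesic in $X_j$.
\item The group $G$ contains $\Z^m$.
\item If $m=1$, then $G$ is virtually cyclic or acylindrically hyperbolic.
\end{enumerate}
\end{restatable*}

\begin{restatable*}{cor}{corTri}\label{cor:tri}
For a coarse median group $G$, exactly one of the following holds.
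\begin{enumerate}
\item $G$ is virtually cyclic.
\item $G$ is acylindrically hyperbolic.
\item $G$ is quasi-isometric to a product of two unbounded coarse median spaces, and contains $\Z^2$.
\end{enumerate}
The third case occurs if and only if no asymptotic cone of $G$ has a cut point and $G$ is infinite.
\end{restatable*}

We derive these statements from Theorem~\ref{thm:actions}, which also covers many actions that are neither proper nor cobounded. Applied to subgroups, it gives the following.

\begin{restatable*}{thm}{thmTits}\label{thm:tits}
Let $K$ be a finitely generated subgroup of a coarse median group of rank at most $n$. Then either $K$ is virtually abelian, or a subgroup of index at most $n!$ in $K$ acts on a hyperbolic graph with two independent loxodromic elements. In the second case, $K$ contains a non-abelian free group.
\end{restatable*}

\begin{restatable*}{cor}{corLattice}\label{cor:lattice}
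Let $\Lambda$ be a lattice in a connected almost simple algebraic group of rank at least two over a local field. Then every homomorphism from $\Lambda$ to a coarse median group has finite image.
\end{restatable*}

The invariance of the median is used throughout. We make no claim about groups which admit only non-invariant coarse medians.

The usual way to make a coarse median exact is to pass to an asymptotic cone. A cone sees only one scale, so conclusions drawn from it come with sublinear errors. We work instead with the set of \emph{all} sequences in $X$, modulo bounded distance along an ultrafilter. In the language of non-standard analysis, this is the set of galaxies of $X$. It is a median algebra of finite rank, and identities in it translate into uniformly bounded errors in $X$.

The proof has three steps. First, we show that this median algebra has enough gate maps. Here we use the median metric on asymptotic cones constructed in~\cite{Zei16}. Second, we prove a substitute for the flipping and double skewering lemmas of~\cite{CS11}. A convex set that cannot be flipped determines a canonical fixed galaxy, and this galaxy is represented by central elements. Third, we adapt the counting argument of~\cite[Section~5]{CS11} to find strongly separated walls in each irreducible factor. These walls describe the factors in terms of gate maps, which allows us to transfer the decomposition back to $X$.

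\subsection{Plan of the paper}
Section~\ref{sec:pre} lists the results that we quote. Section~\ref{sec:gal} introduces the median algebra of galaxies, and Section~\ref{sec:split} decomposes it in the presence of a group action. In Section~\ref{sec:actions} we return to the coarse median space and construct the contracting elements and hyperbolic graphs. The theorems above are deduced in Section~\ref{sec:groups}.

\section{Prerequisites}\label{sec:pre}
\subsection{Median algebras}
Let $(M,\mu)$ be a median algebra, with intervals $\I(x,y)=\{z\mid\mu(x,y,z)=z\}$. A \emph{halfspace} is a non-empty convex set $\fh$ with non-empty convex complement $\fh^*$, and $\{\fh,\fh^*\}$ is a \emph{wall}. A wall \emph{cuts} a set if both of its sides meet that set. Two walls, or their sides, are \emph{transverse} if each side of one meets each side of the other. The following facts are standard; see~\cite{Rol98} and~\cite[Sections~4--6]{Bow13}.
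\begin{enumerate}[label=(M\arabic*)]
\item Disjoint non-empty convex sets are separated by a wall. Thus identities can be checked wall by wall, the median lying on the side of the majority.
\item Finitely many pairwise intersecting convex sets have a common point.
\item The rank is at most $n$ if and only if there are no $n+1$ pairwise transverse walls. In this case, the convex hull of $A$ is $J^n(A)$, where $J(A)=A\cup\mu(A,A,M)$.
\end{enumerate}
For $p\in M$, we write $u\leq_p v$ if $u\in\I(p,v)$. This is a partial order, and
\begin{equation}\label{eq:join}
u,v\in\I(p,e)\quad\Longrightarrow\quad u,v\leq_p\mu(u,v,e).
\end{equation}

A \emph{gate} of $x$ in a convex set $C$ is a point $\pi_C(x)\in C$ which lies in $\I(x,y)$ for all $y\in C$. It is unique if it exists. Suppose that every point has a gate in $C$. A wall which cuts $C$ cannot separate $x$ from $\pi_C(x)$. It follows that $\pi_C$ is a morphism of median algebras. It also follows that, for convex $C'$, the set $\pi_C(C')$ is convex and is cut by exactly those walls which cut both $C$ and $C'$.

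\subsection{Asymptotic cones}
Fix a non-principal ultrafilter $\omega$ on $\N$. The following is~\cite[Propositions~3.3 and~5.1]{Zei16}, which builds on~\cite{Bow14a}. Its proof uses the scaling factors only through the condition $\lim_\omega\rho_i=\infty$.

\begin{prop}\label{prop:cone}
Let $X$ be a geodesic space with a coarse median of finite rank. Let $(X_\omega,d_\omega,\mu_\omega)$ be an asymptotic cone, with arbitrary base points and scaling factors $\rho_i$. Then there are a metric $d'$ on $X_\omega$ and a constant $L$ such that $d_\omega\leq d'\leq Ld_\omega$, and $d'(x,y)+d'(y,z)=d'(x,z)$ whenever $y\in\I(x,z)$.
\end{prop}

\subsection{Hyperbolic graphs}
An action on a hyperbolic graph $T$ is of \emph{general type} if there are two independent loxodromic elements. The group then contains a non-abelian free subgroup. For the first two facts below, see~\cite[Section~3]{CCMT15} and~\cite[Section~4]{Man08}.
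\begin{enumerate}[label=(H\arabic*)]
\item If $K$ has unbounded orbits in $T$ and is not of general type, then some set of one or two points in $\partial T$ is preserved by every isometry which normalizes $K$.
\item If $K$ fixes $\xi\in\partial T$, there is a homogeneous \emph{Busemann quasimorphism} $\beta\colon K\to\R$ such that $|\beta(f)|$ is the stable translation length of $f$. For each quasi-geodesic ray $(x_l)$ converging to $\xi$, there is $c$ such that $\limsup_l d_T(x_l,fx_l)\leq|\beta(f)|+c$ for all $f\in K$.
\item Suppose that to any two vertices $x,y$ of a graph we assign a connected subgraph $L(x,y)$ containing them. Suppose that, for some $c$, the subgraph $L(x,y)$ always lies in the $c$-neighbourhood of $L(x,z)\cup L(z,y)$, and has diameter at most $c$ if $d(x,y)\leq1$. Then the graph is hyperbolic~\cite[Proposition~3.1]{Bow14b}.
\item Let a group have an action of general type on a countable hyperbolic graph. Consider a random walk whose step distribution has finite support generating the group as a semigroup. Then its position at time $N$ is loxodromic with probability tending to $1$ as $N\to\infty$~\cite[Theorem~1.4]{MT18}.
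\end{enumerate}
Recall also that a homogeneous quasimorphism is constant on conjugacy classes and is a homomorphism on abelian subgroups.

\section{The median algebra of galaxies}\label{sec:gal}
Throughout this section, $X$ is a geodesic space with a base point $o$ and a coarse median $\mu$ of rank at most $n$.

\subsection{Galaxies and internal sets}\label{sub:internal}
We identify two sequences $(x_i)$ and $(y_i)$ in $X$ if $\lim_\omega d(x_i,y_i)<\infty$. The class $[x_i]$ is called a \emph{galaxy}, and $M$ denotes the set of all galaxies. All constant sequences define the same galaxy, which we again denote by $o$.

``Almost all'' refers to $\omega$, and $O(1)$ stands for a sequence with finite $\omega$-limit. For $x,y\in M$, the sequence $d(x,y)=(d(x_i,y_i))_i$ is defined up to $O(1)$. Since $\mu$ is coarsely Lipschitz, it induces a ternary operation on $M$.

\begin{prop}
The set $M$ is a median algebra of rank at most $n$.
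\end{prop}
\begin{proof}
Take $k$ galaxies and choose representatives. For each $i$, apply the second axiom to their $i$-th terms to get $\lambda_i\colon\Pi_i\to X$. We may assume that $\Pi_i$ is generated by $k$ marked elements whose images approximate these terms. Then $|\Pi_i|\leq2^{2^k}$, so for almost all $i$ we obtain the same marked median algebra $\Pi$. The maps $\lambda_i$ define a morphism $\Pi\to M$ whose image contains the given galaxies. Hence the median axioms hold in $M$.

The transversality of $n+1$ walls is witnessed by finitely many points. Such walls would therefore pull back to $n+1$ pairwise transverse walls of some $\Pi$, which is impossible.
\end{proof}

If $z\in\I(x,y)$, then comparing $\mu(x,x,z)$ with $\mu(x,y,z)$ gives
\begin{equation}\label{eq:interval}
d(x,z)\leq\kappa\,d(x,y)+O(1).
\end{equation}
The next observation turns statements about $M$ into uniform statements about $X$.

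\begin{lem}\label{lem:uniform}
Let $\varphi_i\colon E_i\to[0,\infty]$ be functions on non-empty sets. If $\lim_\omega\varphi_i(e_i)<\infty$ for every choice of $e_i\in E_i$, then $\lim_\omega\sup\varphi_i<\infty$.
\end{lem}
\begin{proof}
Choose $e_i$ with $\varphi_i(e_i)\geq\min\{i,\sup\varphi_i\}-1$.
\end{proof}

\begin{defi}
A subset of $M$ is \emph{internal} if it has the form $[A_i]=\{[x_i]\mid x_i\in A_i\}$ for non-empty sets $A_i\subseteq X$. It is \emph{internally bounded} if each $A_i$ can be chosen bounded. The bound may depend on $i$.
\end{defi}

If $A,B,C$ are internal, then so is $\mu(A,B,C)$. It is internally bounded if two of the three sets are, because $\mu(x,x,y)$ is uniformly close to $x$ in $X$. By (M3), convex hulls of internal sets are internal, and those of internally bounded sets are internally bounded. Two internal sets $[A_i]$ and $[B_i]$ are disjoint if and only if $\lim_\omega d(A_i,B_i)=\infty$.

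For a sequence of radii $t=(t_i)$, let $Q(t)$ be the convex hull of the internal set given by the closed balls of radius $t_i$ about $o$. Let $g$ be an isometry of $X$ which preserves the coarse median structure. Then $g$ acts termwise on $M$ and fixes the galaxy $o$. It also preserves $Q(t)$, since balls of equal radius about $o$ and $go$ are at Hausdorff distance at most $d(o,go)$.

\subsection{Gates}
Coarse gate maps and coarse convex hulls are studied in~\cite{Bow18}. We need the following exact version.

\begin{prop}\label{prop:gates}
Let $C=[C_i]$ be an internal convex set. Then every point of $M$ has a gate in $C$, and there are maps $\pi_i\colon X\to C_i$ with $\pi_C([x_i])=[\pi_i(x_i)]$. Moreover, $d(\pi_Cx,\pi_Cy)\leq\kappa\,d(x,y)+O(1)$.
\end{prop}

The proof rests on a completeness property of $M$.

\begin{lem}\label{lem:max}
Let $p\in M$, and let $D\subseteq M$ be an internally bounded internal set in which any two elements have an upper bound for $\leq_p$. Then $D$ has a greatest element.
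\end{lem}
\begin{proof}
Write $D=[D_i]$ with $D_i$ bounded. For $a\in D_i$, put
\[
\delta_i(a)=\sup_{u\in D_i}d(u,\mu(p_i,a,u))<\infty.
\]
Choose $a_i\in D_i$ with $\rho_i:=\delta_i(a_i)\leq\inf\delta_i+1$, and let $a=[a_i]$. If $\rho=O(1)$, then $a$ is the greatest element.

Suppose instead that $\lim_\omega\rho_i=\infty$. The galaxies $x$ with $\lim_\omega d(x_i,a_i)/\rho_i<\infty$ form a subalgebra, which maps by a morphism to the asymptotic cone with base points $a_i$ and scaling factors $\rho_i$. We pull back the metric $d'$ of Proposition~\ref{prop:cone} along this map.

If $w\in D$ and $a\leq_pw$, then $\mu(p,a,w)=a$. So $d(a,w)\leq\rho+O(1)$, and $d'(a,w)\leq L$. Among these $w$, choose $b=[b_i]$, with $b_i\in D_i$, such that $d'(a,b)$ is within $1/(2\kappa)$ of the supremum.

By the choice of $a_i$, there are $u_i\in D_i$ with $d(u_i,\mu(p_i,b_i,u_i))\geq\rho_i-2$. Let $w\in D$ be an upper bound of $b$ and $u=[u_i]$. Then $b\in\I(a,w)$, so $d'(b,w)\leq1/(2\kappa)$. Since $u=\mu(p,w,u)$, we also have
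\[
\rho\leq d(\mu(p,w,u),\mu(p,b,u))+O(1)\leq\kappa\,d(b,w)+O(1).
\]
Dividing by $\rho$ and taking the limit gives $1\leq1/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gates}]
Let $x\in M$ and pick $c\in C$. The set $D=C\cap\I(c,x)=\mu(c,x,C)$ is internally bounded, and by~\eqref{eq:join} it satisfies the hypothesis of Lemma~\ref{lem:max} for $\leq_c$. Let $a$ be its greatest element. For $y\in C$, the point $w=\mu(x,a,y)$ lies in $D$ and satisfies $a\leq_cw$. Hence $w=a$, and $a$ is the gate of $x$.

For $x\in X$, let $\pi_i(x)$ be a point $a\in C_i$ which minimizes $\sup_{y\in C_i}d(a,\mu(x,a,y))$ up to an error $1$. Now let $[x_i]$ be a galaxy. By Lemma~\ref{lem:uniform}, this supremum is $O(1)$ at a representative of its gate, and therefore also at $\pi_i(x_i)$. So $[\pi_i(x_i)]$ is the gate.

The last assertion follows from $\pi_Cx=\mu(x,\pi_Cx,\pi_Cy)$ and $\pi_Cy=\mu(y,\pi_Cx,\pi_Cy)$.
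\end{proof}

\subsection{Thick walls}
Halfspaces need not be internal, so we single out those which internal sets can control.

\begin{defi}
Let $Y\subseteq M$ be an internal convex set. A wall of the median algebra $Y$ is \emph{thick} if each of its sides is contained in an internal convex proper subset of $Y$. Its sides are then called thick halfspaces.
\end{defi}

\begin{lem}\label{lem:thick}
Any two distinct points of $Y$ are separated by a thick wall.
\end{lem}
\begin{proof}
In the interval between the two points, choose $a\neq b$ so that the largest number of pairwise transverse walls separating $a$ from $b$ is as small as possible. It suffices to separate $a$ from $b$.

We claim that $\leq_a$ is a total order on $\I(a,b)$. Suppose that $u,v\in\I(a,b)$ are incomparable, so that $a'=\mu(a,u,v)$ differs from both. A wall separating $a'$ from $u$ separates $\{a,v\}$ from $\{u,b\}$. A wall separating $a'$ from $v$ separates $\{a,u\}$ from $\{v,b\}$. Every wall of the first kind is transverse to every wall of the second kind, so the pair $a',u$ contradicts minimality.

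Along a geodesic from $a_i$ to $b_i$, the function $z\mapsto d(a_i,\mu(a_i,b_i,z))$ runs from $O(1)$ to $d(a_i,b_i)+O(1)$ with uniformly bounded jumps. Hence there is $c\in\I(a,b)$ with $d(a,c)=d(a,b)/2+O(1)$. In particular, $c\neq a,b$. Let $\pi=\mu(a,b,\cdot)$ be the gate map onto $\I(a,b)$. Then $\fh=\{z\in Y\mid c\leq_a\pi(z)\}$ is a halfspace which contains $b$ but not $a$.

Write $Y=[Y_i]$ and put
\[
A_i=\{z\in Y_i\mid d(a_i,\mu(a_i,b_i,z))\geq d(a_i,c_i)^{1/2}\}.
\]
By~\eqref{eq:interval}, we have $\fh\subseteq[A_i]$. On the other hand, $[A_i]$ lies in the convex set $\{z\in Y\mid\pi(z)\neq a\}$. So the convex hull of $[A_i]$ is an internal convex proper subset of $Y$ containing $\fh$. Exchanging $a$ and $b$ gives the same for $\fh^*$.
\end{proof}

\section{Splitting the median algebra}\label{sec:split}
Let a group $H$ act on $X$ by isometries with unbounded orbits, and suppose that the coarse median structure is uniformly $H$-invariant. For a finite set $S\subseteq H$, put
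\[
\Min_r(S)=\{x\in X\mid d(x,sx)\leq r\text{ for all }s\in S\}.
\]
In this section and the next, we assume the following condition, where $Z(H)$ denotes the centre.
\begin{enumerate}[label=(Z)]
\item There is a finite set $S\subseteq H$ such that each $\Min_r(S)$ lies in a bounded neighbourhood of $Z(H)o$.
\end{enumerate}
It holds if all the sets $\Min_r(S)$ are bounded, which is the analogue of having no fixed point at infinity in~\cite{CS11}. It also holds for the action of a finitely generated group on its Cayley graph, by Lemma~\ref{lem:centralizer} below.

The group $\Gamma=H^\N$ acts termwise on $M$ by automorphisms, and its orbits are internal. We regard $H$ as the diagonal subgroup. By (Z), every galaxy fixed by $H$ has the form $zo$ with $z$ central in $\Gamma$.

Let $Y$ be the convex hull of $\Gamma o$. It is internal and $\Gamma$-invariant, and it has more than one point. From now on, walls and halfspaces are those of $Y$. Every halfspace meets $\Gamma o$, since its complement is a convex proper subset of $Y$.

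\subsection{Moving convex sets into halfspaces}
\begin{prop}\label{prop:compress}
\begin{enumerate}
\item The convex hull of every $\Gamma$-orbit in $Y$ is $Y$.
\item Let $C\subsetneq Y$ be an internal convex set and $\fh\subseteq C$ a thick halfspace. Then $\gamma C\subseteq\fh$ for some $\gamma\in\Gamma$.
\item If $\fh\subseteq\fk$ are thick halfspaces, then $\gamma\fk\subseteq\fh$ for some $\gamma\in\Gamma$.
\end{enumerate}
\end{prop}

The main case is that of a convex set which cannot be moved off itself.

\begin{lem}\label{lem:unflippable}
Let $C\subsetneq Y$ be an internal convex set such that any two of its $\Gamma$-translates meet. Then no point lies in all translates of $C$, and every halfspace contained in $C$ contains a translate of $C$.
\end{lem}
\begin{proof}
Call a halfspace \emph{large} if it contains a translate of $C$. Any two large halfspaces meet. For $y\in Y$, let
\[
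U(y)=\{u\in Y\mid\text{every halfspace containing $u$ but not $y$ is large}\}.
\]
This set is convex, and $U(\gamma y)=\gamma U(y)$. It contains $y$ and all the gates $\pi_{\gamma C}(y)$.

The set $V=\{o\}\cup\{\gamma\pi_C(\gamma^{-1}o)\mid\gamma\in\Gamma\}$ consists of $o$ and its gates in the translates of $C$. It is internal by Proposition~\ref{prop:gates}. A point outside the convex hull of $V$ lies in a halfspace disjoint from $V$, and such a halfspace is not large. Thus $U(o)$ is the convex hull of $V$, and is internal.

Let $x=[x_i]\in Y$ be arbitrary. Since $C\neq Y$, there is a point $y=[y_i]\notin C$ with $y_i\in Ho$. Put $t_i=d(x_i,y_i)$ and
\[
D=U(o)\cap Q(t)=\mu(o,U(o),Q(t)).
\]
This set is convex, internally bounded and $H$-invariant. Any two points $u,v\in D$ lie in the convex hull of a finite subset of $V$. By (M2), the corresponding translates of $C$ have a common point $e$, and then $u,v\in\I(o,e)$. So $\mu(u,v,e)\in D$ is an upper bound of $u$ and $v$ for $\leq_o$.

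By Lemma~\ref{lem:max}, $D$ has a greatest element. It is fixed by $H$, so it equals $zo$ for a central element $z\in\Gamma$. Translating by $\gamma\in\Gamma$, we obtain for every orbit point $w=\gamma o$ that
\begin{equation}\label{eq:central}
zw\in U(w)\qquad\text{and}\qquad U(w)\cap\gamma Q(t)\subseteq\I(w,zw).
\end{equation}

We claim that $z^{-1}x\notin C$. Suppose otherwise. Let $w=z^{-1}y$, and choose $\gamma$ with $\gamma_io=z_i^{-1}y_i$. By the choice of $t$, the convex set $\gamma Q(t)$ contains both $w$ and $z^{-1}x$, so it contains $\pi_C(w)$. Now~\eqref{eq:central} gives $\pi_C(w)\in\I(w,y)$. Choose a halfspace $\fk\supseteq C$ with $y\notin\fk$. Since $\I(w,y)$ meets $\fk$, we have $w\in\fk$. Thus $\fk^*$ contains $y=zw\in U(w)$ but not $w$. So $\fk$ and $\fk^*$ are both large, which is impossible. This proves the claim, and with it the first assertion.

Finally, let $\fh\subseteq C$ be a halfspace, and apply the above to a point $x\in\fh\cap\Gamma o$. Then $z^{-1}x\notin\fh$, while $x\in U(z^{-1}x)$ by~\eqref{eq:central}. Hence $\fh$ is large.
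\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compress}]
The convex hull of an orbit is internal and $\Gamma$-invariant, so (i) follows from the first assertion of the lemma.

For (ii), the lemma allows us to assume that $\gamma_1C\cap C=\emptyset$ for some $\gamma_1$. Then $\gamma_1C\subseteq\fh^*$. Choose an internal convex set $C'\subsetneq Y$ containing $\fh^*$. Suppose that the translates of $C'$ meet pairwise. The lemma applies to the disjoint halfspaces $\fh^*$ and $\gamma_1\fh$ after translation: both $\fh^*\subseteq C'$ and $\fh\subseteq\gamma_1^{-1}C'$ contain a translate of $C'$. These two translates are disjoint, a contradiction. Hence $\gamma_2C'\cap C'=\emptyset$ for some $\gamma_2$, and $\gamma_2\gamma_1C\subseteq\gamma_2C'\subseteq\fh$.

For (iii), apply (ii) to an internal convex proper subset containing $\fk$.
\end{proof}

\subsection{Strongly separated walls}
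Join two thick walls by an edge if they are not transverse, and let $\W_1,\dots,\W_m$ be the components of the resulting graph. Walls in different components are transverse, so $m\leq n$. Lemma~\ref{lem:thick} gives $m\geq1$. The group $\Gamma$ permutes the components. We also write $\fh\in\W_j$ if $\fh$ is a side of a wall in $\W_j$.

The next proposition produces strongly separated walls in the sense of~\cite{BC12}. Its proof is adapted from~\cite[Proposition~5.1]{CS11}.

\begin{prop}\label{prop:separated}
For each $j$ there are $\fh\subseteq\fk$ in $\W_j$ such that no wall of $\W_j$ is transverse to both.
\end{prop}

\begin{lem}\label{lem:sector}
If $\fb,\fw\in\W_j$, then $\fb$ contains a thick halfspace which is not transverse to $\fw$.
\end{lem}
\begin{proof}
Call a thick halfspace \emph{bad} if every thick halfspace inside it is transverse to $\fw$. Suppose that $\fb$ is bad.

Let $\fa\supseteq\fb$ be thick. Both $\fw$ and $\fw^*$ meet $\fa$. If $\fa$ is not transverse to $\fw$, then one of them, say $\fw$, is contained in $\fa$. Choose $\gamma$ with $\gamma\fa\subseteq\fb$. For all $l\geq1$ we have $\gamma^l\fw\subseteq\fb$, so $\gamma^l\fw$ is transverse to $\fw$. Then the halfspaces $\gamma^l\fw$ are pairwise transverse, which contradicts finite rank. So $\fa$ is transverse to $\fw$, and we conclude that $\fb^*$ is bad as well.

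A thick wall which is not transverse to $\fb$ has a side inside $\fb$ or $\fb^*$. That side is bad, and hence so is the other one. By connectedness, every halfspace in $\W_j$ is bad. This is absurd, since $\fw$ is not transverse to itself.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:separated}]
For $\fh\subseteq\fk$ in $\W_j$, let $\nu(\fh,\fk)\leq n$ be the largest number of pairwise transverse halfspaces which contain $\fh$ and are contained in $\fk$. Choose $\fh_1\subseteq\fh_2$ so that $\nu=\nu(\fh_1,\fh_2)$ is maximal. Choose $\gamma$ with $\gamma\fh_2\subseteq\fh_1$, and put $\fh_0=\gamma\fh_1$. Then also $\nu(\fh_0,\fh_1)=\nu$.

Suppose that $\fw\in\W_j$ is transverse to $\fh_0$ and $\fh_2$. Then it is transverse to every halfspace between them. Lemma~\ref{lem:sector} gives thick halfspaces $\fa\subseteq\fh_0$ and $\fb\subseteq\fh_2^*$ which are not transverse to $\fw$. Each of them lies in one side of $\fw$, and we may assume that $\fa\subseteq\fw$. If $\fb\subseteq\fw^*$, then $\nu(\fa,\fb^*)>\nu$. Therefore $\fb\subseteq\fw$.

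By the lemma again, $\fw^*$ contains a thick halfspace $\fc$ which is not transverse to $\fh_1$. It lies in $\fh_1$ or in $\fh_1^*$. In the first case, $\fw^*$ and the halfspaces between $\fh_1$ and $\fh_2$ show that $\nu(\fc,\fb^*)>\nu$. In the second case, $\fw$ and the halfspaces between $\fh_0$ and $\fh_1$ show that $\nu(\fa,\fc^*)>\nu$. Both are impossible, so $\fh_0\subseteq\fh_2$ is the required pair.
\end{proof}

\subsection{The product decomposition}\label{sub:product}
For each $j$, fix $\fh_j\subseteq\fk_j$ as in Proposition~\ref{prop:separated}. By Proposition~\ref{prop:compress}(ii), there are internal convex sets $A_j,B_j$ and thick halfspaces $\fa_j,\fb_j$ with
\[
\fa_j\subseteq A_j\subseteq\fh_j,\qquad\fb_j\subseteq B_j\subseteq\fk_j^*.
\]
A thick wall outside $\W_j$ is transverse to $\fa_j$ and $\fb_j$, so it cuts $A_j$ and $B_j$. A wall which cuts both $A_j$ and $B_j$ is transverse to $\fh_j$ and $\fk_j$. Thus a thick wall cuts the internal convex set $P_j=\pi_{A_j}(B_j)$ if and only if it is not in $\W_j$.

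Let $F_j$ be the image of $Y$ under the composition of the gate maps $\pi_{P_l}$, $l\neq j$, in some order. If $m=1$, this means $F_1=Y$. Then $F_j$ is internal and convex, and the thick walls which cut it are exactly those of $\W_j$. Put $p_j=\pi_{F_j}$. By Lemma~\ref{lem:thick}, two points of $Y$ have the same image under $p_j$ if and only if no wall of $\W_j$ separates them.

\begin{prop}\label{prop:product}
The map $p=(p_1,\dots,p_m)\colon Y\to F_1\times\dots\times F_m$ is an isomorphism of median algebras, and for $x,y\in Y$ we have
\[
d(x,y)\leq\kappa\sum_jd(p_jx,p_jy)+O(1).
\]
An element $\gamma\in\Gamma$ maps $\W_j$ to $\W_l$ if and only if $p_l\circ\gamma=p_l\circ\gamma\circ p_j$ on $Y$.
\end{prop}
\begin{proof}
The map $p$ is a morphism, and it is injective by Lemma~\ref{lem:thick}. Let $Y'$ be the set of $x\in Y$ with the following property: for all $j$ and all $y\in Y$, there is $w\in Y$ with $p_jw=p_jx$ and $p_lw=p_ly$ for $l\neq j$. This can be expressed in terms of the components $\W_j$ alone, so $Y'$ is $\Gamma$-invariant. It is convex: if $x\in\I(x',x'')$, and $w',w''$ serve for $x',x''$, then $\mu(w',w'',x)$ serves for $x$.

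The map $\pi_{P_j}$ sets the $j$-th coordinate to a constant and preserves the others. Hence $Y'$ contains $\pi_{P_1}\cdots\pi_{P_m}(o)$, with $w=\pi_{P_j}(y)$. By Proposition~\ref{prop:compress}(i), we get $Y'=Y$. Changing one coordinate at a time shows that $p$ is surjective.

Given $x,y\in Y$, let $x^j$ have the first $j$ coordinates of $y$ and the remaining coordinates of $x$. Then
\[
x^{j-1}=\mu(x^{j-1},x^j,p_jx),\qquad x^j=\mu(x^{j-1},x^j,p_jy).
\]
So $d(x^{j-1},x^j)\leq\kappa\,d(p_jx,p_jy)+O(1)$, and summing over $j$ gives the inequality.

No wall of $\W_j$ separates $x$ from $p_jx$, so the last identity holds if $\gamma\W_j=\W_l$. If $\gamma\W_j\neq\W_l$, then $p_l\circ\gamma\circ p_j$ is constant on $Y$, whereas $p_l\circ\gamma$ is not.
\end{proof}

We record some further data. Choose an internal convex set $C_j\subsetneq Y$ containing $\fb_j^*$. It contains $\fa_j$, so there is $\gamma_j\in\Gamma$ with $\gamma_jC_j\subseteq\fa_j$. Positive powers of $\gamma_j$ have the same property, so we may assume that $\gamma_j$ preserves every component. Let $q_j$ be the unique point of $p_j(P_j)$. Then
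\begin{equation}\label{eq:bottleneck}
\begin{gathered}
B_j\cup C_j=Y,\qquad p_j(\gamma_jC_j)\cap p_j(B_j)=\emptyset,\\
q_j\in\I(p_jx,p_jy)\quad\text{for all }x\in\gamma_jC_j,\ y\in B_j.
\end{gathered}
\end{equation}
Indeed, the two images are separated by $\fh_j$. For the last assertion, note that $x\in A_j$, so $\pi_{A_j}(y)$ lies in $P_j\cap\I(x,y)$.

\section{Rank rigidity for actions}\label{sec:actions}
We keep the assumptions of Section~\ref{sec:split}. For $A\subseteq X$, put $J(A)=A\cup\mu(A,A,X)$, and let $X_H=H\cdot J^n(Ho)$. This is an $H$-invariant coarse convex hull of the orbit $Ho$. The constant sequence $X_H$ represents $Y$, so $X_H$ is coarsely convex by Lemma~\ref{lem:uniform}. After a bounded change of $\mu$, we may assume that $\mu$ maps $X_H^3$ into $X_H$.

There is a constant $r_0$ such that any $x,y\in X_H$ are joined in $X_H$ by a chain of at most $d(x,y)+3$ steps of length at most $r_0$. To find one, apply $\mu(x,y,\cdot)$ to points spaced along a geodesic, and move the results into $X_H$.

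\begin{thm}\label{thm:actions}
Let $H$ act by isometries, with unbounded orbits, on a geodesic space $X$ with a uniformly $H$-invariant coarse median structure of rank at most $n$. Assume \textup{(Z)}. Then there are $1\leq m\leq n$, coarsely convex sets $X_1,\dots,X_m\subseteq X_H$ with coarsely Lipschitz coarse gate maps $p_j$, a subgroup $H_0$ of index at most $m!$, elements $g_j\in H_0$, and hyperbolic graphs $T_j$ with vertex set $X_H$, such that the following holds.
\begin{enumerate}
\item The map $(p_1,\dots,p_m)\colon X_H\to\prod_jX_j$ is a quasi-isometry and commutes with the medians up to bounded error.
\item The distance $d(p_j(fx),p_j(f\,p_j(x)))$ is bounded independently of $f\in H_0$ and $x\in X_H$.
\item The sequence $(p_j(g_j^lo))_{l\in\Z}$ is a contracting quasi-geodesic in $X_j$.
\item The group $H_0$ acts on $T_j$, the element $g_j$ is loxodromic, and $d_{T_j}(x,y)\leq d(p_jx,p_jy)+5$.
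\item For every $\varepsilon$ there are $l$ and $\varepsilon'$ with the following property. If $f\in H_0$ moves $g_j^lo$ and $g_j^{-l}o$ by at most $\varepsilon$ in $T_j$, then $d(p_j(fo),p_j(o))\leq\varepsilon'$.
\end{enumerate}
\end{thm}

The proof occupies the rest of this section.

\subsection{From galaxies to bounded errors}
We represent $F_j,B_j,C_j$ by sequences of subsets of $X_H$, the maps $p_j$ by sequences of maps as in Proposition~\ref{prop:gates}, and $\gamma_j,q_j$ by sequences. By~\eqref{eq:bottleneck} and Lemma~\ref{lem:uniform}, we may thicken the representatives of $B_j$ and $C_j$ by a fixed amount, so that they cover $X_H$ for almost all $i$.

To lighten the notation, we write $X_j$ and $g_j$ for the $i$-th terms of $F_j$ and $\gamma_j$, and we keep the letters $p_j,B_j,C_j,q_j$ for the $i$-th terms of the other objects. For $x,y\in X_H$, put
\[
L(x,y)=\{x,y\}\cup\bigcup_{f\in H}f^{-1}\mu(fx,fy,X_H).
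\]
This assignment is $H$-equivariant, and $L(x,y)$ is at uniformly bounded Hausdorff distance from $\mu(x,y,X_H)$.

\begin{lem}\label{lem:transfer}
There is $r$ such that, for every $R$, the following holds for almost all $i$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The sets $X_j,B_j,C_j$ are $r$-convex. The map $p_j$ is a coarse gate map, moves points of $X_j$ by at most $r$, commutes with $\mu$ up to an error $r$, and satisfies $d(p_jx,p_jy)\leq\kappa\,d(x,y)+r$.
\item The image of $X_H$ in $\prod_jX_j$ is $r$-dense, and $d(x,y)\leq\kappa\sum_jd(p_jx,p_jy)+r$ for $x,y\in X_H$.
\item The set $H_0=\{f\in H\mid d(p_jfx,p_jfp_jx)\leq r\text{ for all $j$ and all }x\in X_H\}$ is a subgroup of index at most $m!$. It contains every $g_j$.
\item If $x\in g_jC_j$ and $y\in B_j$, then $d(p_jx,p_jy)\geq R$ and $d(q_j,\mu(p_jx,p_jy,q_j))\leq r$.
\item Call two points of $X_H$ \emph{$j$-far} if some element of $H_0$ maps one of them into $g_jC_j$ and the other into $B_j$, and \emph{$j$-near} otherwise. If $x,y,z\in X_H$ and $u\in L(x,y)$, then $u$ is $j$-near to $\mu(x,z,u)$ or to $\mu(z,y,u)$.
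\end{enumerate}
\end{lem}
\begin{proof}
Parts (a), (b) and (d) follow by applying Lemma~\ref{lem:uniform} to Proposition~\ref{prop:gates}, Proposition~\ref{prop:product} and~\eqref{eq:bottleneck}. The bound $R$ in (d) expresses that two internal sets are disjoint.

(c) For a permutation $\sigma$ of $\{1,\dots,m\}$, let $H_{\sigma,i}$ be the set of $f\in H$ such that, at the index $i$, we have $d(p_{\sigma(j)}fx,p_{\sigma(j)}fp_jx)\leq r$ for all $j$ and $x\in X_H$. We apply Lemma~\ref{lem:uniform} to the last part of Proposition~\ref{prop:product}, first in the variable $x$ and then in $f$. It shows that, for $r$ large enough, these sets cover $H$ for almost all $i$.

By the same proposition, a sequence with $f_i\in H_{\sigma,i}$ for almost all $i$ permutes the components by $\sigma$. Consequently, for almost all $i$, the sets $H_{\sigma,i}$ are pairwise disjoint and satisfy $H_{\sigma,i}H_{\sigma',i}\subseteq H_{\sigma\sigma',i}$. Otherwise, counterexamples chosen at each index would give an element of $\Gamma$ which induces two different permutations. So these sets are the fibres of a homomorphism to the symmetric group, and $H_0$ is its kernel. It contains $g_j$ because $\gamma_j$ preserves every component.

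(e) Suppose that this fails for almost all $i$. The counterexamples define $x,y,z\in Y$ and $u\in\I(x,y)$. They also define elements $\gamma',\gamma''\in\Gamma$ which preserve $\W_j$, such that $\gamma'\fh_j$ and $\gamma'\fk_j$ separate $u$ from $\mu(x,z,u)$, while $\gamma''\fh_j$ separates $u$ from $\mu(z,y,u)$. The first two walls separate $\{u,y\}$ from $\{x,z\}$. The third separates $\{u,x\}$ from $\{y,z\}$, so it is transverse to both. This contradicts the choice of $\fh_j$ and $\fk_j$.
\end{proof}

We fix an index $i$ for which the lemma holds with a large $R$. Parts (i) and (ii) of Theorem~\ref{thm:actions} follow at once. Moreover, for $f\in H_0$ and $x,y\in X_H$,
\begin{equation}\label{eq:quasiaction}
d(p_jfx,p_jfy)\leq\kappa\,d(p_jx,p_jy)+3r.
\end{equation}

We now fix $j$ and drop it from the notation. We write $x\approx y$ if $d(x,y)$ is bounded by a constant which depends only on $r$, $r_0$, the coarse median and its invariance constant. Finitely many such constants occur below, and none depends on $R$ or $i$. By (d) and~\eqref{eq:quasiaction}, far points satisfy $d(px,py)\geq(R-3r)/\kappa$. We take $R$ so large that
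\begin{equation}\label{eq:near}
\text{$x$ and $y$ are near whenever $px\approx py$, and in particular whenever $x\approx y$.}
\end{equation}

\subsection{Contracting elements}
Since $gC\cap B=\emptyset$ and $B\cup C=X_H$, we have $gC\subseteq C$. Define
\[
\tau\colon X_H\to\Z\cup\{\pm\infty\},\qquad\tau(x)=\sup\{l\in\Z\mid x\in g^lC\}.
\]
Then $\tau(gx)=\tau(x)+1$. Also $\tau\geq0$ on $C$ and $\tau\leq0$ on $B$.

If $\tau(y)<l<\tau(x)$, then $g^{-l}x\in gC$ and $g^{-l}y\in B$, so $x$ and $y$ are far. Thus $\tau$ changes by at most $1$ between near points. Using the chains in $X_H$, we conclude that $\tau$ is finite and that $|\tau(x)-\tau(y)|\leq d(x,y)+3$.

In the same situation, (d) gives $q\approx\mu(pg^{-l}x,pg^{-l}y,q)$. Apply the map $p\circ g^l$ and use (a) and (c). With $v_l=p(g^lq)$, we obtain
\begin{equation}\label{eq:contract}
v_l\approx\mu(px,py,v_l)\qquad\text{whenever }\tau(y)<l<\tau(x).
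\end{equation}
By~\eqref{eq:near}, the points $v_l$ and $g^lq$ are near, so $|\tau(v_l)-l-\tau(q)|\leq1$. Moreover, $d(v_l,v_{l+1})\leq\kappa\,d(q,gq)+r$. Since $\tau$ is coarsely Lipschitz, $(v_l)$ is a quasi-geodesic. It is contracting in $X_j$ by~\eqref{eq:contract}. The sequence $p(g^lo)$ stays at bounded distance from $(v_l)$, which proves (iii).

\subsection{Hyperbolic graphs}
The following construction is in the spirit of the hyperbolic spaces built from separated walls in~\cite{Gen19,PSZ24}. Let $T$ be the graph with vertex set $X_H$ in which two vertices are joined if both lie in $L(x,y)$ for some near pair $x,y$. The group $H_0$ acts on $T$.

Near points are at distance at most $1$ in $T$. Hence $T$ is connected, and since $x$ is near to $px$, we get $d_T(x,y)\leq d(px,py)+5$.

We check (H3) for the subgraphs spanned by the sets $L(x,y)$. They are connected by~\eqref{eq:near}, because $\mu(x,y,\cdot)$ maps chains to chains with uniformly bounded steps. By (e), the set $L(x,y)$ lies in the $1$-neighbourhood of $L(x,z)\cup L(z,y)$. Finally, let $u,v\in L(x,y)$ for a near pair $x,y$. Intervals in $M$ are convex, so $L(u,v)$ lies in a uniformly bounded neighbourhood of $L(x,y)$ in $X$. Its diameter in $T$ is therefore at most $3$. Thus $T$ is hyperbolic.

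Next we show that $\tau$ is $4$-Lipschitz on $T$. Let $x,y$ be near, and let $l$ be the smaller of $\tau(x)$ and $\tau(y)$. Both points lie in $g^lC$, where $\tau\geq l$, and in $g^{l+2}B$, where $\tau\leq l+2$. These two sets are uniformly coarsely convex, so every point of $L(x,y)$ is near to a point of each. Hence $l-1\leq\tau\leq l+3$ on $L(x,y)$, as required. Since $\tau(g^lo)=\tau(o)+l$, the element $g$ is loxodromic. This proves (iv).

For (v), take $l>4\varepsilon+|\tau(o)|$, and put $x=g^lo$ and $y=g^{-l}o$. If $f\in H_0$ moves $x$ and $y$ by at most $\varepsilon$ in $T$, then $\tau(f^{-1}y)<0<\tau(f^{-1}x)$. By~\eqref{eq:contract}, we have $q\approx\mu(pf^{-1}x,pf^{-1}y,q)$. Applying $p\circ f$ gives
\[
p(fq)\approx\mu(px,py,p(fq)).
\]
The set $\mu(px,py,X)$ is bounded and does not depend on $f$. Since $d(p(fo),p(fq))\leq\kappa\,d(o,q)+r$, this proves (v) and completes the proof of Theorem~\ref{thm:actions}.\qed

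\section{Coarse median groups and their subgroups}\label{sec:groups}
Let $G$ be a coarse median group, $X$ its Cayley graph and $o=1$. We extend the coarse median to $X$ so that it takes values in $G$. Then $X_H\subseteq G$ for every subgroup $H$, and $X_G=G$.

\subsection{Centralizers}
The first part of the next lemma is the pigeonhole argument familiar from $\mathrm{CAT}(0)$ groups; compare~\cite{Rua01}.

\begin{lem}\label{lem:centralizer}
Let $S\subseteq G$ be finite. Then each $\Min_r(S)$ lies in a bounded neighbourhood of the centralizer $Z_G(S)$, and $Z_G(S)$ is finitely generated.
\end{lem}
\begin{proof}
It suffices to consider vertices $a\in\Min_r(S)$. The tuple $(a^{-1}sa)_{s\in S}$ takes only finitely many values, and two vertices with the same tuple lie in the same coset $Z_G(S)a$. This proves the first assertion. It follows that the galaxies fixed by $S$ are exactly those represented by sequences in $Z_G(S)$.

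Suppose that $Z_G(S)$ is not finitely generated. Then it contains elements $z_i$, of length $\rho_i\to\infty$, none of which is a product of shorter elements of $Z_G(S)$. Let $z=[z_i]$, and fix an integer $N\geq2\kappa(2\kappa)^n$. For $0\leq l\leq N$, let $a_l$ be the gate of $z$ in $Q_l=Q(l\rho/N)$. Then $a_0=o$, $a_N=z$, and $a_l$ is the gate of $a_{l+1}$ in $Q_l$. Each $a_l$ is fixed by $S$, because $S$ fixes $z$ and preserves $Q_l$.

The operation $J$ multiplies Hausdorff distances by at most $2\kappa$, up to an additive constant. So every point of $Q_{l+1}$ is within $(2\kappa)^n\rho/N+O(1)$ of a point of $Q_l$. By~\eqref{eq:interval}, we get $d(a_l,a_{l+1})\leq\rho/2+O(1)$. Represent the $a_l$ by sequences in $Z_G(S)$, taking $(1)$ for $a_0$ and $(z_i)$ for $a_N$. For almost all $i$, this writes $z_i$ as a product of $N$ shorter elements of $Z_G(S)$, a contradiction.
\end{proof}

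\subsection{Rank rigidity}
\thmRank
\begin{proof}
Lemma~\ref{lem:centralizer}, applied to a generating set, gives (Z) for $H=G$. So (i)--(iii) follow from Theorem~\ref{thm:actions}.

Suppose that $m=1$. Then $G_0=G$ and $p_1$ is a quasi-isometry. By Theorem~\ref{thm:actions}(v), for every $\varepsilon$ there is $l$ such that only finitely many elements move both $g_1^l$ and $g_1^{-l}$ by at most $\varepsilon$ in $T_1$. So $g_1$ is a loxodromic WPD element. A group with such an element is virtually cyclic or acylindrically hyperbolic~\cite[Theorem~1.2]{Osi16}. This proves (v).

For (iv), we first find an element which is loxodromic on every $T_j$. As in~\cite{FLM18}, we use a random walk. By (H1), there is a finite index subgroup $G_1\leq G_0$ which, for each $j$, either is of general type on $T_j$ or fixes a point of $\partial T_j$. Replace the $g_j$ by powers lying in $G_1$. For the indices of the second kind we have Busemann quasimorphisms $\beta_j$ with $\beta_j(g_j)\neq0$. Let $\Delta$ bound their defects.

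The value $\beta_j(g_1^{a_1}\cdots g_m^{a_m})$ differs by at most $m\Delta$ from a non-zero linear form in $a\in\Z^m$. Hence some $f\in G_1$ has $|\beta_j(f)|>\Delta$ for all these $j$. Choose a step distribution on $G_1$ as in (H4), with so much mass at $f$ that the mean of each $\beta_j$ exceeds $\Delta$ in absolute value. By the law of large numbers, every $\beta_j$ is non-zero at time $N$ with probability tending to $1$. Together with (H4), this yields $g\in G_1$ which is loxodromic on all $T_j$.

By Lemma~\ref{lem:centralizer}, the group $Z_G(g)\cap G_0$ has a finite generating set $S$. Its centre is $A=Z_G(S)\cap G_0$, an abelian group containing $g$. For $a\in\Z^m$, use (i) to choose $x_a\in G$ with $p_j(x_a)$ uniformly close to $p_j(g^{a_j})$ for every $j$. An element $s\in S$ moves each power of $g$ by exactly $d(1,s)$. By~\eqref{eq:quasiaction} and (i), all the points $x_a$ therefore lie in a single set $\Min_{r'}(S)$. By Lemma~\ref{lem:centralizer}, there are $f_a\in A$ at uniformly bounded distance from $x_a$.

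The group $A$ fixes the attracting point of $g$ in $\partial T_j$. Let $\chi_j\colon A\to\R$ be the associated Busemann homomorphism, so that $\chi_j(g)\neq0$. By Theorem~\ref{thm:actions}(iv), the distance $d_{T_j}(f_a,g^{a_j})$ is bounded independently of $a$. Hence so is $\chi_j(f_a)-a_j\chi_j(g)$. The image of $(\chi_1,\dots,\chi_m)$ thus spans $\R^m$, and $A$ contains $\Z^m$.
\end{proof}

\corTri
\begin{proof}
We may assume that $G$ is infinite. By Theorem~\ref{thm:rank}, one of the three cases holds. In the first two, every asymptotic cone has a cut point; see~\cite{Sis16} for the second. In the third, the factors are quasi-geodesic, being Lipschitz retracts of the product. So every asymptotic cone is homeomorphic to a product of two path-connected spaces with more than one point, and has no cut point.
\end{proof}

\subsection{Subgroups and homomorphisms from lattices}
\thmTits
\begin{proof}
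We may assume that $K$ is infinite. The group $H=K\cdot Z_G(K)$ is finitely generated by Lemma~\ref{lem:centralizer}, and it contains its own centralizer. So the same lemma gives (Z), and Theorem~\ref{thm:actions} applies to $H$. The subgroup $K_0=K\cap H_0$ is normal in $H_0$ and has index at most $n!$ in $K$. Suppose that $K_0$ is not of general type on any $T_j$. We show that $K$ is virtually abelian.

If $K_0$ has bounded orbits in $T_j$, then by normality it moves all the points $g_j^lo$ by a uniformly bounded amount. So it fixes both endpoints of $g_j$. Otherwise, (H1) gives a set of one or two boundary points which is preserved by $K_0$ and by $g_j$. These points are endpoints of $g_j$. In all cases, a finite index subgroup $K_1\leq K_0$ fixes an endpoint $\xi_j$ of $g_j$ for every $j$. Let $\beta_j\colon K_1\to\R$ be the Busemann quasimorphism at $\xi_j$.

We claim that, for every $t$, only finitely many $f\in K_1$ satisfy $\max_j|\beta_j(f)|\leq t$. Let $\Phi$ be a finite set of such elements. The constants below depend on $t$ but not on $\Phi$.

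By (H2), there is $\varepsilon$ such that every $f\in\Phi$ moves $g_j^lo$ by at most $\varepsilon$ in $T_j$, for all $l$ sufficiently far out in the direction of $\xi_j$. For a suitable exponent $l_j$, Theorem~\ref{thm:actions}(v) therefore applies to all the conjugates $g_j^{-l_j}fg_j^{l_j}$. Using~\eqref{eq:quasiaction}, we get
\[
d\bigl(p_j(fg_j^{l_j}o),p_j(g_j^{l_j}o)\bigr)\leq\kappa\varepsilon'+3r\qquad\text{for all }f\in\Phi.
\]
Choose $x\in X_H$ with $d(p_jx,p_j(g_j^{l_j}o))\leq r$ for all $j$. By~\eqref{eq:quasiaction} and Lemma~\ref{lem:transfer}(b), there is a constant $t'$ with $d(x,fx)\leq t'$ for all $f\in\Phi$. So $x^{-1}\Phi x$ lies in the ball of radius $t'$ in $G$. This bounds $|\Phi|$ and proves the claim.

The $\beta_j$ are constant on conjugacy classes, so all conjugacy classes of $K_1$ are finite. Since $K_1$ is finitely generated, its centre has finite index.
\end{proof}

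\corLattice
\begin{proof}
The image $K$ has property (T), and in particular it is finitely generated. By Haettel's theorem~\cite[Theorem~A]{Hae20}, no finite index subgroup of $\Lambda$ has an action of general type on a hyperbolic space. So $K$ is virtually abelian by Theorem~\ref{thm:tits}, and a virtually abelian group with property (T) is finite.
\end{proof}

\begin{ex}
An irreducible cocompact lattice in $\mathrm{PSL}_2(\R)\times\mathrm{PSL}_2(\R)$ is a coarse median group of rank two, through its action on the product of two hyperbolic planes. It is not virtually a direct product of two infinite groups. So the decomposition in Theorem~\ref{thm:rank} need not be algebraic, and Corollary~\ref{cor:lattice} does not extend to lattices in products of rank one groups.
\end{ex}

\end{document}
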